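\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\newtheorem{exam}[thm]{EXAMPLE}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{{\rm Tr}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pr}[1]{|#1\rangle\langle #1|}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sC}{\mathsf{C}}

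\begin{document}

\title{Collisions, Cloning, and the Threshold for\\ Quantum Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
We determine when a particle that has collided with a particle from a heat bath can still carry quantum information. For the thermal attenuator, the thermal amplifier, Gaussian displacement noise, generalized amplitude damping, and independent bit and phase flips, the quantum capacity is positive exactly when the channel is not antidegradable. These results follow from a general theorem: A channel has zero quantum capacity if and only if all of its tensor powers satisfy an operator inequality of Schwarz type. The proof applies Hardy's uncertainty principle to the fluctuations of symmetric $N$-particle states. It also yields the exact error thresholds, $14.64\%$ and $16.24\%$, of the BB84 and six-state protocols with one-way post-processing.
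\end{abstract}

\medskip
\leftline{\footnotesize{\qquad Mathematics subject classification numbers: 81P47, 81P94, 82C40}}
\leftline{\footnotesize{\qquad Quantum Capacity, Binary Collisions, Uncertainty Principle}}

\section{Introduction}

\subsection{Collisions with a heat bath}

In Kac's model of a gas \cite{Kac}, a collision rotates a pair of velocities through an angle $\vartheta$. Carlen, Carvalho and Loss \cite{CCL} replaced the rotation by a unitary $U$ that commutes with the energy of the pair. They showed that, for symmetric states of many particles, the effect of collisions on one particle is described by the quantum Wild convolution $\rho\star\rho'$, which is an average over $U$ of $\tr_2[U(\rho\otimes\rho')U^*]$.

Fix one collision $U$, and draw the second particle from a Gibbs state $\rho_G$. The result is a linear map
\begin{equation}\label{collision}
\Lambda(\rho)=\tr_2[U(\rho\otimes\rho_G)U^*]\ .
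\end{equation}
If the particles are oscillators and $U$ is Kac's rotation of their phase space coordinates, then $\Lambda$ is the {\em thermal attenuator}, the standard model of an optical link. Its parameters are the transmissivity $\eta=\cos^2\vartheta$ and the mean occupation number $\nu$ of $\rho_G$. For two-level particles one obtains the {\em generalized amplitude damping channel}.

The {\em quantum capacity} $Q(\Lambda)$ is the largest number of qubits per use that can be sent through $\Lambda$ with vanishing error. Our question is for which parameters it is positive. The two basic bounds are due to Holevo and Werner \cite{HW} and to the impossibility of cloning; see \cite{LKAW} for the latter.

\begin{thm}[Known bounds]
For the thermal attenuator,
$$Q\geq \log\frac{\eta}{1-\eta}-(\nu+1)\log(\nu+1)+\nu\log\nu\ ,\qquad\text{and}\qquad Q=0\quad\text{if}\quad \eta\leq\frac{\nu+1/2}{\nu+1}\ .$$
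\end{thm}

For every $\nu>0$ these bounds leave an interval of $\eta$ undecided. At $\nu=1$ it is $0.75<\eta\leq0.8$. Mele, Catalano, Fanizza, Giovannetti and Lami \cite{Mele} recently proved that $Q>0$ for
$$\eta>\frac{8\nu^2+9\nu+2}{4(2\nu+1)(\nu+1)}\ ,$$
and at $\nu=1$ they reached $\eta=0.7841$ with a numerically optimized input. They list the exact region of positivity as an open problem. The same problem arises for random displacements with variance $\sigma^2$ in each quadrature. Here the two basic bounds leave the range $1/\sqrt e\leq\sigma<1/\sqrt2$ open \cite{GKP,HW}; see \cite{Mele,Lin} for the latest progress.

We prove that the no-cloning bound is the true threshold. The attenuator has $Q>0$ for all $\eta>(\nu+1/2)/(\nu+1)$, and displacement noise has $Q>0$ for all $\sigma<1/\sqrt2$ (Theorem~\ref{gauss}). The no-cloning bound is also the threshold for generalized amplitude damping at every temperature, and for independent bit and phase flips (Theorem~\ref{qubit}). All of this follows from Theorem~\ref{main}, which characterizes the channels with $Q=0$.

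A closely related question is how large an error rate quantum key distribution can tolerate when the post-processing uses one-way communication. For BB84, the rate of $11\%$ in \cite{SP} was raised to $12.4\%$ in \cite{KGR} and to $12.9\%$ in \cite{SRS}, while $14.6\%$ is an upper bound \cite{Fuchs}. For the six-state protocol, the corresponding bounds are $14.59\%$ \cite{KR} and about $16.3\%$ \cite{KGR}. Corollary~\ref{qkd} closes both gaps.

Both \cite{CCL} and this paper consider binary collisions, and both replace a problem about symmetric states of $N$ particles by a simpler problem at $N=\infty$. There, the limit retains the one-particle marginal. Our code words are superpositions of product states that all have the same limiting marginal, so we must go one order further and retain the fluctuations. Symmetric code words were used for capacity thresholds in \cite{Ag}, and a Gaussian limit of the depolarizing channel is studied in \cite{Ah}. Like \cite{Mele}, we use two code words and compare the uncertainty of the receiver with that of the environment. Giving one code word a very small weight is also a known device \cite{LW}. The new ingredients are a code word that {\em grows} like a Gaussian, and the use of Hardy's uncertainty principle \cite{Hardy} to control what the environment learns.

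\subsection{Quantum channels}

All Hilbert spaces are separable, inner products are linear in the second argument, and logarithms are natural. A {\em channel} from $\cH_A$ to $\cH_B$ is a map of the form $\Lambda(\rho)=\tr_E[V\rho V^*]$, where $V:\cH_A\to\cH_B\otimes\cH_E$ is an isometry. The space $\cH_E$ is the {\em environment}, and $\Lambda^c(\rho)=\tr_B[V\rho V^*]$. The adjoint $\Lambda^\dagger(K)=V^*KV$ is unital and completely positive. Every such map obeys the Schwarz inequality \cite{Choi}
\begin{equation}\label{schwarz}
\Lambda^\dagger(K)^*\Lambda^\dagger(K)\leq\Lambda^\dagger(K^*K)\ .
\end{equation}
For a positive matrix $\rho$, whatever its trace, put $S(\rho)=-\tr[\rho\log\rho]$. For a vector $\Theta$ in a tensor product, $\Theta^B$ denotes the marginal of $\pr{\Theta}$ on $\cH_B$.

Three facts about $Q$ follow from its definition \cite{Wilde}. It does not increase when $\Lambda$ is composed on either side with another channel. It satisfies $Q(\Lambda^{\otimes N})=NQ(\Lambda)$. Finally, if $Q(\Lambda)>0$, then composing powers $\Lambda^{\otimes N}$ with an encoding and a decoding channel produces qubit channels arbitrarily close to the identity. We also need the coding theorem of Lloyd, Shor and Devetak \cite{Dev}: In finite dimensions, for each density matrix $\varrho$ on $\cH_A^{\otimes N}$,
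\begin{equation}\label{lsd}
NQ(\Lambda)\geq S(\Lambda^{\otimes N}(\varrho))-S((\Lambda^{c})^{\otimes N}(\varrho))\ .
\end{equation}

A channel $\Lambda$ is {\em antidegradable} in case there is a channel from $\cH_A$ to $\cH_B\otimes\cH_B$ both of whose marginals are $\Lambda$. Equivalently, $\Lambda$ is obtained from $\Lambda^c$ by applying a further channel. This property is preserved by mixtures, by tensor products, and by composition on either side with any channel.

\section{Channels with zero capacity}

\subsection{The cloning inequality}

\begin{defi}[Cloning inequality]
A channel $\Lambda$ satisfies the {\em cloning inequality} in case, for all bounded operators $K$ on $\cH_B$,
\begin{equation}\label{clone}
2\,\Lambda^\dagger(K)^*\Lambda^\dagger(K)\leq\Lambda^\dagger(K^*K+KK^*)\ .
\end{equation}
\end{defi}

Thus $\Lambda$ violates the inequality exactly when there are $K$ and unit vectors $\psi,\phi$ with
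\begin{equation}\label{violate}
2|\ip{\phi}{\Lambda^\dagger(K)\psi}|^2>\tr[\Lambda(\pr\psi)(K^*K+KK^*)]\ .
\end{equation}
For normal $K$, \eqref{clone} is just \eqref{schwarz}. In general it is a form of the Arthurs--Kelly bound \cite{AK} on the noise in a joint measurement of two observables. The next two examples show that it holds for both of the standard classes of channels with zero capacity, which are discussed in \cite{SS}.

\begin{exam}\label{anti}
Let $\Lambda$ be antidegradable, and let $W$ be an isometry for the channel with two outputs. Let $K$ and $K'$ denote the same operator acting on the first and on the second output. Put $\Theta=W\psi$. Since $2\Lambda^\dagger(K)=W^*(K+K')W$, and since $K^*$ commutes with $K'$,
$$4\|\Lambda^\dagger(K)\psi\|^2\leq\|(K+K')\Theta\|^2=2\|K\Theta\|^2+2\Re\ip{K'^*\Theta}{K^*\Theta}\leq2\|K\Theta\|^2+2\|K^*\Theta\|^2\ .$$
Hence \eqref{clone} holds.
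\end{exam}

\begin{exam}
Suppose that $\Lambda$ remains completely positive when composed with transposition. The Schwarz inequality for $K\mapsto\Lambda^\dagger(K^T)$ gives $\Lambda^\dagger(K)^*\Lambda^\dagger(K)\leq\Lambda^\dagger(KK^*)$. Adding \eqref{schwarz} yields \eqref{clone}.
\end{exam}

\begin{exam}\label{qex}
Let $\Lambda$ be a qubit channel, and put $\lambda_j=\frac12\tr[\sigma_j\Lambda(\sigma_j)]$, where the $\sigma_j$ are the Pauli matrices. Take $K=\lambda_x\sigma_x-i\lambda_y\sigma_y$, $\psi=|0\rangle$ and $\phi=|1\rangle$. Then
$$\Re\ip{\phi}{\Lambda^\dagger(K)\psi}=\lambda_x^2+\lambda_y^2\qquad\text{and}\qquad K^*K+KK^*=2(\lambda_x^2+\lambda_y^2)\ .$$
Hence $\Lambda$ violates the cloning inequality whenever $\lambda_x^2+\lambda_y^2>1$. By a change of basis, the same is true for any two of the three axes.
\end{exam}

\begin{thm}[Characterization of zero capacity]\label{main}
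A channel $\Lambda$ has $Q(\Lambda)=0$ if and only if $\Lambda^{\otimes N}$ satisfies the cloning inequality for every $N$. In particular, a single instance of \eqref{violate} implies that $Q(\Lambda)>0$.
\end{thm}

The work lies in the last statement, and the argument runs as follows. A violation gives the receiver two observables whose averages over $N$ particles behave like a position and a momentum. They carry added noise, with variances $\alpha$ and $\beta$ such that $\alpha\beta<1/4$. We may therefore choose $\gamma$ with
$$\beta<\gamma<\frac1{4\alpha}\ .$$
One code word is the ground state of this oscillator. The other has the wave function $e^{\gamma x^2}$, cut off at a large distance $L$ and left unnormalized.

Because $\gamma<1/(4\alpha)$, the second code word seldom produces a position reading near the origin, in spite of its enormous weight. So the receiver's uncertainty about which word was sent stays bounded as $L\to\infty$. Because $\gamma>\beta$, there are operators on the receiver's side, of arbitrarily small norm, that turn the second code word into a vector having a fixed overlap with the first. The environment cannot detect the action of such an operator, and this forces its uncertainty to diverge. The difference of the two uncertainties is, up to normalization, the right side of \eqref{lsd}.

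We first put a violation into a normal form.

\begin{defi}[Resolving pair]
Let $\Psi,\Phi$ be orthonormal vectors in a finite dimensional Hilbert space. Self-adjoint operators $Y,Z$ {\em resolve} $(\Psi,\Phi)$ in case
\begin{equation}\label{resolve}
Y\Psi=\tfrac1{\sqrt2}\Phi+\xi\qquad\text{and}\qquad Z\Psi=\tfrac i{\sqrt2}\Phi+\zeta\ ,
\end{equation}
where $\xi$ and $\zeta$ are orthogonal to both $\Psi$ and $\Phi$, $\Re\ip\xi\zeta=0$, and $\|\xi\|\|\zeta\|<1/2$.
\end{defi}

\begin{lm}[Normal form]\label{normal}
Let $\Lambda$ be a finite dimensional channel that violates \eqref{clone}. Then there are orthonormal vectors $\psi,\phi\in\cH_A$ and self-adjoint operators $Y,Z$ on $\cH_B$ that resolve $(V\psi,V\phi)$.
\end{lm}

\begin{proof}
Choose $K$ and a unit vector $\psi$ at which \eqref{clone} fails. Adding a constant to $K$ changes both sides of \eqref{clone} by the same operator, so we may assume that $\ip\psi{\Lambda^\dagger(K)\psi}=0$. The vector $\Lambda^\dagger(K)\psi$ is not zero. Let $\phi$ be its normalization, and put $\Psi=V\psi$, $\Phi=V\phi$.

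Write $K=K_1+iK_2$ with $K_j$ self-adjoint. Then $K_j\Psi=z_j\Phi+\xi_j$ with $\xi_j$ orthogonal to $\Psi$ and $\Phi$. The violation reads
$$|z_1|^2+|z_2|^2+\|\xi_1\|^2+\|\xi_2\|^2<|z_1+iz_2|^2\ .$$
Hence $\|\xi_1\|^2+\|\xi_2\|^2<2\Delta$, where $\Delta=|\Im\overline{z_1}z_2|$. In particular, $z_1,z_2$ is a real basis of $\C$.

For $z\in\C$, let $K(z)$ be the real linear combination of $K_1$ and $K_2$ such that $K(z)\Psi=z\Phi+\xi(z)$ with $\xi(z)$ orthogonal to $\Phi$. The quadratic form $z\mapsto\|\xi(z)\|^2$ on $\C=\R^2$ has determinant at most $\|\xi_1\|^2\|\xi_2\|^2/\Delta^2<1$. Let $e^{i\varphi}$ and $ie^{i\varphi}$ be its principal axes. Take $Y=K(e^{i\varphi}/\sqrt2)$ and $Z=K(ie^{i\varphi}/\sqrt2)$, and replace $\phi$ by $e^{i\varphi}\phi$. Then \eqref{resolve} holds with $\Re\ip\xi\zeta=0$, and $\|\xi\|^2\|\zeta\|^2$ is one quarter of the determinant.
\end{proof}

\subsection{Fluctuations about a product state}

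Let $\Psi$ be a unit vector in a finite dimensional space $\cH$. For a self-adjoint operator $A$ with $\ip\Psi{A\Psi}=0$, define its {\em fluctuation} on $\cH^{\otimes N}$ by
$$A_N=\frac1{\sqrt N}\sum_{j=1}^NA^{(j)}\ ,$$
where $A^{(j)}$ acts on the $j$th factor. Let $\cF$ be the Bose Fock space over $\Psi^\perp$, with vacuum $\Omega$ and field operators $R(v)=a(v)+a^*(v)$. The Weyl relations give, for real $t_j$,
\begin{equation}\label{weyl}
\ip\Omega{e^{it_1R(v_1)}\cdots e^{it_kR(v_k)}\Omega}=\exp\Big(-\frac12\sum_jt_j^2\|v_j\|^2-\sum_{j<l}t_jt_l\ip{v_j}{v_l}\Big)\ .
\end{equation}
The next lemma is the quantum central limit theorem of Cushen and Hudson \cite{CH}, in the simple form that we need.

\begin{lm}[Limit of fluctuations]\label{clt}
Let $A_1,\dots,A_k$ be self-adjoint with $\ip\Psi{A_j\Psi}=0$. Let $f_1,\dots,f_k$ be Fourier transforms of finite complex measures on $\R$. Then
$$\lim_{N\to\infty}\ip{\Psi^{\otimes N}}{f_1(A_{1,N})\cdots f_k(A_{k,N})\Psi^{\otimes N}}=\ip\Omega{f_1(R(A_1\Psi))\cdots f_k(R(A_k\Psi))\Omega}\ .$$
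\end{lm}

\begin{proof}
For $f_j(y)=e^{it_jy}$, the expectation on the left is the $N$th power of a one-particle expectation. By Taylor's formula, the latter equals $1+m/N+O(N^{-3/2})$, where $m$ is the exponent in \eqref{weyl} with $v_j=A_j\Psi$. The general case follows by integrating over the $t_j$ and using dominated convergence.
\end{proof}

Now suppose that $Y,Z$ resolve $(\Psi,\Phi)$. Put
$$\alpha=\|\xi\|^2\ ,\qquad\beta=\|\zeta\|^2\ ,\qquad\theta=\Im\ip\xi\zeta\ ,\qquad X=\tfrac1{\sqrt2}\big(|\Phi\rangle\langle\Psi|+|\Psi\rangle\langle\Phi|\big)\ .$$
Since $4\alpha\beta<1$, we can fix $\omega>0$ and $\gamma$ such that
\begin{equation}\label{params}
\beta<\gamma<\kappa:=\frac1{4(\alpha+\omega)}\ .
\end{equation}
Let $\chi$ be a smooth function of compact support with $0\leq\chi\leq1$ and $\chi=1$ on $[-1,1]$. For $L\geq1$ and a constant $C>0$, define
$$w(y)=e^{-y^2/4\omega}\ ,\quad\Omega_0(x)=\pi^{-1/4}e^{-x^2/2}\ ,\quad f_L(x)=C\chi(x/L)e^{\gamma x^2}\ ,\quad g_L=f_L/\Omega_0\ .$$

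\begin{defi}[Code words]\label{words}
The two code words are
$$\Theta_0=g_L(X_N)\Psi^{\otimes N}\qquad\text{and}\qquad\Theta_1=\Psi^{\otimes N}\ .$$
For $s\in\R$, we also define $u(s)=w(Y_N)e^{isZ_N}\Theta_0$. The dependence on $N$ and $L$ is suppressed.
\end{defi}

Both code words are symmetric, and both belong to $({\rm span}\{\Psi,\Phi\})^{\otimes N}$. The norm of $\Theta_0$ diverges as $N$ and then $L$ tend to infinity, but the vectors $u(s)$ have finite limiting inner products.

\begin{lm}[The limiting Gram matrix]\label{gram}
For a suitable choice of $C$ there are constants $a>b\geq0$ and $0<c\leq1$ such that, for all real $s,t$,
\begin{equation}\label{gramlim}
\lim_{L\to\infty}\lim_{N\to\infty}\ip{u(s)}{u(t)}=e^{a(s^2+t^2)+2bst}\ ,
\end{equation}
and such that $\lim_{N\to\infty}\ip{\Theta_1}{u(0)}\geq c$ for all $L\geq1$.
\end{lm}

\begin{proof}
Separate the mode $\Phi$ from the others, so that $\cF=L^2(\R)\otimes\cF'$ and $\Omega=\Omega_0\otimes\Omega'$. Then $R(\Phi/\sqrt2)=x$ and $R(i\Phi/\sqrt2)=p=-i\,{\rm d}/{\rm d}x$. By \eqref{resolve} and Lemma~\ref{clt}, in the limit $N\to\infty$ we may replace $X_N$, $Y_N$, $Z_N$ by $x$, $x+R(\xi)$, $p+R(\zeta)$. The vector $u(s)$ is then replaced by the $\cF'$-valued function
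$$x\mapsto f_L(x+s)\,w(x+R(\xi))\,e^{isR(\zeta)}\Omega'\ .$$
By \eqref{weyl} and $\ip\xi\zeta=i\theta$,
$$\ip{e^{isR(\zeta)}\Omega'}{e^{ikR(\xi)}e^{itR(\zeta)}\Omega'}=e^{-\beta(s-t)^2/2}\,e^{-\alpha k^2/2-ik\theta(s+t)}\ .$$
The second factor is the characteristic function of $G-\theta(s+t)$, where $G$ is a centered Gaussian random variable of variance $\alpha$. Also, ${\mathbb E}\,w^2(y+G)=2\sqrt{\kappa\omega}\,e^{-2\kappa y^2}$. Therefore
\begin{equation}\label{gramL}
\lim_{N\to\infty}\ip{u(s)}{u(t)}=2\sqrt{\kappa\omega}\,e^{-\beta(s-t)^2/2}\int_\R f_L(x+s)f_L(x+t)\,e^{-2\kappa(x-\theta(s+t))^2}\dd x\ .
\end{equation}

Since $\gamma<\kappa$, dominated convergence allows us to remove the cutoff. We use
$$\gamma(x+s)^2+\gamma(x+t)^2=2\gamma\Big(x+\frac{s+t}2\Big)^2+\frac\gamma2(s-t)^2$$
and
$$\int_\R e^{2\gamma y^2-2\kappa(y-m)^2}\dd y=\sqrt{\frac{\pi}{2(\kappa-\gamma)}}\,\exp\Big(\frac{2\kappa\gamma m^2}{\kappa-\gamma}\Big)\ ,$$
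with $m=(\theta+\frac12)(s+t)$. The limit of \eqref{gramL} is thus a positive multiple of
$$e^{\delta_1(s-t)^2+\delta_2(s+t)^2}\ ,\qquad\text{where}\quad\delta_1=\frac{\gamma-\beta}2\quad\text{and}\quad\delta_2=\frac{2\kappa\gamma(\theta+\frac12)^2}{\kappa-\gamma}\ .$$
Choose $C$ so that the multiple is $1$. This gives \eqref{gramlim} with $a=\delta_2+\delta_1$ and $b=\delta_2-\delta_1$. We have $a>b$ because $\gamma>\beta$. The Cauchy--Schwarz inequality for $u(s)$ and $u(-s)$ gives $\delta_1\leq\delta_2$, and so $b\geq0$.

In the same way,
$$\lim_{N\to\infty}\ip{\Theta_1}{u(0)}=\int_\R\Omega_0(x)f_L(x)\,{\mathbb E}\,w(x+G)\dd x\ .$$
The integrand is non-negative. On $[-1,1]$ it is strictly positive and independent of $L$, which provides $c$.
\end{proof}

\subsection{The uncertainty principle}

The strict inequality $a>b$ has the following consequence: $u(0)$ can be approximated by combinations of the $u(s)$ with arbitrarily small coefficients. This is a dual form of Hardy's theorem \cite{Hardy}, and the proof is the classical one for that theorem.

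\begin{lm}[Approximation with small coefficients]\label{hardy}
Let $a>b\geq0$ and $\epsilon>0$. Then there are $s_1,\dots,s_r\in\R$ and $c_1,\dots,c_r\in\C$ with $\sum_{j=1}^r|c_j|\leq\epsilon$ such that, with $s_0=0$ and $c_0=-1$,
\begin{equation}\label{small}
\sum_{j,l=0}^r\overline{c_j}c_l\,e^{a(s_j^2+s_l^2)+2bs_js_l}<\epsilon^2\ .
\end{equation}
\end{lm}

\begin{proof}
For $z\in\C$, let $v(z)\in\ell^2$ be the sequence with entries $e^{az^2}(\sqrt{2b}\,z)^k/\sqrt{k!}$, $k\geq0$. For real $s,t$, the inner product $\ip{v(s)}{v(t)}$ is the right side of \eqref{gramlim}. It therefore suffices to show that $v(0)$ lies in the closure of the set of finite sums $\sum c_jv(s_j)$ with $s_j\in\R$ and $\sum|c_j|\leq\epsilon$.

This set is convex and invariant under multiplication by phases. If $v(0)$ is not in its closure, there is a vector $F\in\ell^2$ such that the entire function $h(z)=\ip F{v(z)}$ satisfies
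\begin{equation}\label{sep}
|h(0)|>\epsilon\sup_{s\in\R}|h(s)|\ .
\end{equation}
In particular, $h$ is bounded on $\R$. Moreover,
$$|h(Re^{i\varphi})|\leq\|F\|\,e^{R^2(a\cos2\varphi+b)}\qquad\text{for all }R\geq0\ .$$
Since $a>b$, there is $\varphi_0\in(0,\pi/2)$ with $a\cos2\varphi_0+b<0$. Then $h$ is bounded on the two sectors $\varphi_0\leq|\varphi|\leq\pi-\varphi_0$, and it tends to zero along the imaginary axis.

The real axis divides the rest of the plane into four sectors of opening $\varphi_0<\pi/2$. The function $h$ is bounded on their boundaries and has order at most $2$, so it is bounded inside them by the Phragm\'en--Lindel\"of theorem. By Liouville's theorem $h$ is constant, and hence zero. This contradicts \eqref{sep}.
\end{proof}

The function $\sum_{j\geq1}c_je^{is_jy}$ is uniformly small on the real line, and yet in $u$ it can stand in for the constant $1$. Such behavior is familiar from the theory of superoscillations \cite{Berry}.

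\subsection{The entropy balance}

\begin{defi}[Equivocation]
For positive matrices $\rho_0,\rho_1$, define
$$\cE(\rho_0,\rho_1)=S(\rho_0)+S(\rho_1)-S(\rho_0+\rho_1)\ .$$
\end{defi}

When $\tr[\rho_0+\rho_1]=1$, this is the conditional entropy of the classical bit $j$ in the state $\rho_0\oplus\rho_1$. The function $\cE$ is non-negative and homogeneous of degree one. By strong subadditivity \cite{LR}, it is jointly concave, and it does not decrease when the same channel is applied to both arguments. A concave homogeneous function is superadditive, and so $\cE$ is increasing in each argument.

For the application to key distribution, we allow a third system $\cH_S$ that belongs neither to the receiver nor to the environment.

\begin{lm}[Two bounds on the equivocation]\label{bounds}
Let $\Theta_0,\Theta_1$ be vectors in a finite dimensional space $\cH_B\otimes\cH_S\otimes\cH_E$, with $\|\Theta_1\|=1$.

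\smallskip
\noindent{\it (i)} For each self-adjoint $Y$ on $\cH_B$,
$$\cE(\Theta_0^B,\Theta_1^B)\leq\|w(Y)\Theta_0\|^2+1+\frac{\|Y\Theta_1\|^2}{2\omega}\ .$$

\noindent{\it (ii)} Let $M$ be an operator on $\cH_B\otimes\cH_S$ with $\|M\|\leq\epsilon$, and suppose that $u=M\Theta_0$ has $\|u\|\geq\epsilon>0$. Then
$$\cE(\Theta_0^E,\Theta_1^E)\geq\frac{|\ip{\Theta_1}u|^2}{\|u\|^2}\log\frac{\|u\|^2}{\epsilon^2}-1\ .$$
\end{lm}

\begin{proof}
For {\it (i)}, let $p_j(y)$ be the weight that $\Theta_j$ gives to the eigenvalue $y$ of $Y$. Measuring $Y$ is a channel, and so
$$\cE(\Theta_0^B,\Theta_1^B)\leq\sum_y\Big(p_0\log\frac{p_0+p_1}{p_0}+p_1\log\frac{p_0+p_1}{p_1}\Big)\ .$$
Since $\log t\leq t-1$, the first term is at most $p_1$, and the second is at most
$$p_1\log\frac{w^2(p_0+p_1)}{p_1}+\frac{p_1y^2}{2\omega}\leq w^2(p_0+p_1)-p_1+\frac{p_1y^2}{2\omega}\ .$$
Sum over $y$, and use $w\leq1$ and $\sum_yp_1=1$.

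For {\it (ii)}, $M^*M\leq\epsilon^2$ implies $u^E\leq\epsilon^2\Theta_0^E$. By the two monotonicity properties of $\cE$,
$$\cE(\Theta_0^E,\Theta_1^E)\geq\cE(\epsilon^{-2}u^E,\Theta_1^E)\geq\cE(\epsilon^{-2}\pr u,\pr{\Theta_1})\ .$$
Put $T=\|u\|^2/\epsilon^2\geq1$ and $F=|\ip{\Theta_1}u|^2/\|u\|^2$. The operator $\epsilon^{-2}\pr u+\pr{\Theta_1}$ has rank at most two. Let $\mu_+\geq\mu_-\geq0$ be its two largest eigenvalues. Testing against $u$ gives $\mu_+\geq T+F$. Hence the last equivocation is
$$\mu_+\log\mu_++\mu_-\log\mu_--T\log T\geq(T+F)\log T-e^{-1}-T\log T\geq F\log T-1\ .\qedhere$$
\end{proof}

\begin{thm}[The receiver's advantage]\label{adv}
Let $\Psi,\Phi$ be orthonormal vectors in a finite dimensional space $\cH_B\otimes\cH_S\otimes\cH_E$. Suppose that they are resolved by an operator $Y$ on $\cH_B$ and an operator $Z$ on $\cH_B\otimes\cH_S$. Then, for suitable $L$ and $N$, the code words of Definition~\ref{words} satisfy
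$$\cE(\Theta_0^E,\Theta_1^E)>\cE(\Theta_0^B,\Theta_1^B)\ ,$$
where the marginals are taken on $\cH_E^{\otimes N}$ and $\cH_B^{\otimes N}$.
\end{thm}

\begin{proof}
Let $a,b,c$ be as in Lemma~\ref{gram}. Given $0<\epsilon<c/4$, take $s_j$ and $c_j$ from Lemma~\ref{hardy}, and define
$$M=\sum_{j=1}^rc_j\,w(Y_N)e^{is_jZ_N}\ ,\qquad u=M\Theta_0=\sum_{j=1}^rc_ju(s_j)\ .$$
The operator $M$ acts only on $(\cH_B\otimes\cH_S)^{\otimes N}$, and $\|M\|\leq\epsilon$ for every $N$. The points $s_j$ are now fixed and finite in number. By Lemma~\ref{gram} and \eqref{small}, we can choose first $L$ and then $N$ so that
$$\big|\|u(0)\|-1\big|<\epsilon\ ,\qquad\|u-u(0)\|<\epsilon\ ,\qquad|\ip{\Theta_1}{u(0)}|>c-\epsilon\ .$$
It follows that $1/2<\|u\|<3/2$ and $|\ip{\Theta_1}u|>c/2$. Also, $u(0)=w(Y_N)\Theta_0$ and $\|Y_N\Theta_1\|^2=\|Y\Psi\|^2=\frac12+\alpha$. Lemma~\ref{bounds} now gives
$$\cE(\Theta_0^B,\Theta_1^B)\leq3+\frac{1+2\alpha}{4\omega}\qquad\text{and}\qquad\cE(\Theta_0^E,\Theta_1^E)\geq\frac{c^2}9\log\frac1{4\epsilon^2}-1\ .$$
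The constants $\alpha$, $\omega$ and $c$ do not depend on $\epsilon$. For small $\epsilon$, the second bound exceeds the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $\Lambda$ is finite dimensional and violates \eqref{clone}. By Lemma~\ref{normal}, Theorem~\ref{adv} applies with $\cH_S=\C$. Its code words have the form $\Theta_j=V^{\otimes N}\psi_j$. Put
$$m=\|\psi_0\|^2+\|\psi_1\|^2\qquad\text{and}\qquad\varrho=\frac1m\big(\pr{\psi_0}+\pr{\psi_1}\big)\ .$$
The two marginals of a vector have the same non-zero eigenvalues, so $S(\Theta_j^B)=S(\Theta_j^E)$. By \eqref{lsd},
$$mNQ(\Lambda)\geq S(\Theta_0^B+\Theta_1^B)-S(\Theta_0^E+\Theta_1^E)=\cE(\Theta_0^E,\Theta_1^E)-\cE(\Theta_0^B,\Theta_1^B)>0\ .$$

Next let $\Lambda$ be any channel for which \eqref{violate} holds. Let $P$ be a projection of finite rank on $\cH_B$. As $P$ increases to the identity, $PKP$ and its adjoint converge strongly to $K$ and $K^*$. Hence we may assume that $K=PKP$. Restrict the input to the span of $\psi$ and $\phi$, and follow $\Lambda$ by the channel $\rho\mapsto P\rho P\oplus\tr[(1-P)\rho]$. The resulting finite dimensional channel satisfies \eqref{violate} with $K\oplus0$. Its capacity is positive and is at most $Q(\Lambda)$. Since $Q(\Lambda^{\otimes N})=NQ(\Lambda)$, a violation by any tensor power also gives $Q(\Lambda)>0$.

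For the converse, observe that \eqref{clone} is preserved by composition. Indeed, let $\Lambda$ satisfy it, and let $\Lambda_1,\Lambda_2$ be channels. Put $K'=\Lambda_2^\dagger(K)$ and $k=\Lambda^\dagger(K')$. By \eqref{schwarz},
$$2\Lambda_1^\dagger(k)^*\Lambda_1^\dagger(k)\leq2\Lambda_1^\dagger(k^*k)\leq\Lambda_1^\dagger\Lambda^\dagger(K'^*K'+K'K'^*)\leq\Lambda_1^\dagger\Lambda^\dagger\Lambda_2^\dagger(K^*K+KK^*)\ .$$
If $Q(\Lambda)>0$, some composition $\Lambda_2\Lambda^{\otimes N}\Lambda_1$ is so close to the identity on a qubit that it violates \eqref{clone}, by Example~\ref{qex}. Then $\Lambda^{\otimes N}$ violates it too.
\end{proof}

\section{Thresholds}

By Theorem~\ref{main} and Example~\ref{anti}, antidegradable channels have $Q=0$, as is well known. We now show that in several basic families every other channel violates the cloning inequality already at $N=1$. The private capacity is at least $Q$ and vanishes for antidegradable channels \cite{Wilde}. Hence Theorem~\ref{gauss} and parts {\it (i)} and {\it (ii)} of Theorem~\ref{qubit} give its threshold as well.

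\subsection{Oscillators}

Let $a$ be the annihilation operator of one oscillator, and let $D(z)=e^{za^*-\overline za}$. For $\tau>0$ and $n\geq\max\{0,\tau-1\}$, the phase-insensitive Gaussian channel $\cG_{\tau,n}$ is defined by
$$\cG_{\tau,n}^\dagger(D(z))=e^{-(2n+1-\tau)|z|^2/2}D(\sqrt\tau z)\ .$$
It multiplies amplitudes by $\sqrt\tau$, and it sends the ground state to the Gibbs state with mean occupation number $n$ \cite{HW}. The thermal attenuator has $\tau=\eta$ and $n=(1-\eta)\nu$. The thermal amplifier has gain $\tau>1$ and $n=(\tau-1)(\nu+1)$. Displacement noise has $\tau=1$ and $n=\sigma^2$.

\begin{thm}[Gaussian thresholds]\label{gauss}
$Q(\cG_{\tau,n})>0$ if and only if $n<\tau-\frac12$. For the attenuator, the amplifier and displacement noise, this condition reads, respectively,
$$\eta>\frac{\nu+1/2}{\nu+1}\ ,\qquad(\tau-1)\nu<\frac12\ ,\qquad\sigma^2<\frac12\ .$$
\end{thm}

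\begin{proof}
Let $\psi$ and $\phi$ be the ground state and the first excited state. Let $K=Pa^*P$, where $P$ projects onto the lowest $k$ levels. The output for $\psi$ has finite energy, and so $KV\psi\to a^*V\psi$ and $K^*V\psi\to aV\psi$ as $k\to\infty$. The two sides of \eqref{violate} therefore tend to $2\tau$ and $2n+1$. If $n<\tau-\frac12$, Theorem~\ref{main} gives $Q>0$.

If $n\geq\tau-\frac12$, then $\cG_{2\tau,2n}$ is a channel, and $\cG_{\tau,n}=\cG_{1/2,0}\circ\cG_{2\tau,2n}$. A balanced beam splitter delivers $\cG_{1/2,0}$ at both of its outputs. Hence $\cG_{\tau,n}$ is antidegradable.
\end{proof}

The proof uses only the two lowest levels of each input oscillator, so the positivity does not depend on having a large supply of energy.

\subsection{Two-level systems}

Let $U$ rotate the span of $|01\rangle$ and $|10\rangle$ through the angle $\vartheta$, and let it fix $|00\rangle$ and $|11\rangle$. For diagonal $\rho_G$, \eqref{collision} is the generalized amplitude damping channel with transmissivity $\eta=\cos^2\vartheta$. Bounds on its capacity are collected in \cite{KSW}.

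\begin{thm}[Qubit thresholds]\label{qubit}
\

\noindent{\it (i)} At every temperature, generalized amplitude damping has $Q>0$ if and only if $\eta>1/2$.

\smallskip
\noindent{\it (ii)} The channel that applies $\sigma_x$ and $\sigma_z$ independently, with probabilities $q_1$ and $q_2$, has $Q>0$ if and only if
$$(1-2q_1)^2+(1-2q_2)^2>1\ .$$
For $q_1=q_2=q\leq1/2$, this means $q<(2-\sqrt2)/4=0.1464\ldots$

\smallskip
\noindent{\it (iii)} The depolarizing channel, which applies each Pauli matrix with probability $p/3$, has $Q>0$ whenever $p<\frac34(1-1/\sqrt2)=0.2196\ldots$
\end{thm}

\begin{proof}
In case {\it (i)}, $\lambda_x=\lambda_y=\cos\vartheta$. In case {\it (ii)}, $\lambda_z=1-2q_1$ and $\lambda_x=1-2q_2$. In case {\it (iii)}, all three $\lambda_j$ equal $1-4p/3$. The statements of positivity now follow from Example~\ref{qex} and Theorem~\ref{main}.

For $\eta\leq1/2$, the channel in {\it (i)} is antidegradable \cite{KSW}. A channel that applies the identity and the Pauli matrices with probabilities $p_0,\dots,p_3$ is antidegradable if and only if
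$$\sum_{j=0}^3p_j^2-4\sqrt{p_0p_1p_2p_3}\leq\frac12\ ;$$
this is the criterion of \cite{Chen} applied to its Choi matrix. In case {\it (ii)}, the left side equals
$$\tfrac14(1+\lambda_x^2)(1+\lambda_z^2)-\tfrac14(1-\lambda_x^2)(1-\lambda_z^2)=\tfrac12(\lambda_x^2+\lambda_z^2)\ .\qedhere$$
\end{proof}

In case {\it (ii)} with $q_1=q_2$, random codes stop at $q\approx0.110$. In case {\it (iii)} they stop at $p\approx0.1893$. The latter value has been improved in a long line of work, including \cite{DSS,FW,Ag,KG,Ah}, but we know of no earlier bound that reaches $0.2196$.

Theorem~\ref{main} also has an operational form. The optimal fidelity for cloning the four eigenstates of $\sigma_x$ and $\sigma_y$ is $F_*=\frac12+\frac1{2\sqrt2}$ \cite{Bruss}.

\begin{cl}[Beating the cloner]
A channel $\Lambda$ has $Q(\Lambda)>0$ if and only if, for some $N$, some encoding and decoding of one qubit through $\Lambda^{\otimes N}$ transmits these four states with mean fidelity greater than $F_*$. The constant $F_*$ cannot be lowered.
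\end{cl}

\begin{proof}
The mean fidelity of the resulting qubit channel is $\frac12+\frac14(\lambda_x+\lambda_y)$. If it exceeds $F_*$, then $\lambda_x^2+\lambda_y^2>1$, and so $Q(\Lambda)>0$. The converse is immediate from the definition of $Q$. After a change of basis, the channel of Theorem~\ref{qubit}{\it (ii)} with $q=(2-\sqrt2)/4$ has mean fidelity $F_*$ and zero capacity.
\end{proof}

\subsection{One-way key distribution}

We work in the usual asymptotic setting of collective attacks. Alice and Bob share independent copies of a mixture of Bell states, and Eve holds a purification; see \cite{KGR} for the reduction to this case. Let $P(e,f)$ be the probability of bit error $e\in\{0,1\}$ and phase error $f\in\{0,1\}$. After both parties measure $\sigma_z$, Alice has a uniformly distributed bit $x$, Bob has $x\oplus e$, and Eve has the unnormalized vector
$$\phi_{x,e}=\sum_f(-1)^{xf}\sqrt{P(e,f)}\,|e,f\rangle\ .$$
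Put $P_e=P(e,0)+P(e,1)$ and $D_e=P(e,0)-P(e,1)$. Then $\|\phi_{x,e}\|^2=P_e$ and $\ip{\phi_{0,e}}{\phi_{1,e}}=D_e$. Omitting any $e$ with $P_e=0$, define
$$\lambda=P_0-P_1\qquad\text{and}\qquad\mu=\sum_e\frac{D_e^2}{P_e}\ .$$

Let $\sX$ and $\sY$ be the strings of Alice and Bob from $N$ copies. By the theorem of Devetak and Winter \cite{DW}, the optimal key rate with public communication from Alice to Bob is
\begin{equation}\label{dw}
K_\to=\sup_N\ \sup_{\sU,\sT}\ \frac1N\big[I(\sU:\sY|\sT)-I(\sU:E|\sT)\big]\ .
\end{equation}
Here $I$ is the conditional mutual information, and $(\sU,\sT)$ is any pair of random variables that Alice generates from $\sX$.

\begin{thm}[Positivity of the one-way key rate]\label{key}
$K_\to>0$ if and only if $\lambda^2+\mu>1$.
\end{thm}

\begin{proof}
Suppose that $\lambda^2+\mu>1$. Then $\lambda$ and $\mu$ are both non-zero. Define an isometry from $\C^2$ to $\cH_B\otimes\cH_S\otimes\cH_E$, with $\cH_S=\C^2\otimes\C^2$, by
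$$V|x\rangle=\sum_e|x\oplus e\rangle\otimes|x,e\rangle\otimes\phi_{x,e}\ .$$
On $\cH_B\otimes\cH_S$, let $J=\sigma_x\otimes\sigma_y\otimes\sum_e(D_e/P_e)\pr e$, and let $\sigma_z^B$ denote $\sigma_z$ acting on $\cH_B$. Direct computation gives
$$V^*\sigma_z^BV=\lambda\sigma_z\ ,\qquad V^*JV=\mu\sigma_y\ ,\qquad V^*J^2V=\mu\ .$$
With $|\pm\rangle=(|0\rangle\pm|1\rangle)/\sqrt2$, take
$$\Psi=V|+\rangle\ ,\qquad\Phi=V|-\rangle\ ,\qquad Y=\frac{\sigma_z^B}{\sqrt2\,\lambda}\ ,\qquad Z=-\frac J{\sqrt2\,\mu}\ .$$
Then \eqref{resolve} holds with $\|\xi\|^2=(1-\lambda^2)/(2\lambda^2)$ and $\|\zeta\|^2=(1-\mu)/(2\mu)$. Since $Y$ and $Z$ anticommute, $\Re\ip\xi\zeta=0$. The condition $\|\xi\|\|\zeta\|<1/2$ is exactly $\lambda^2+\mu>1$. Thus Theorem~\ref{adv} applies. Write its code words as $\Theta_j=V^{\otimes N}\psi_j$.

The system $\cH_S$ holds a copy of $x$. Hence $\Theta_j^B$ and $\Theta_j^E$ are what Bob and Eve receive when Alice's string $x'\in\{0,1\}^N$ is classical and has weight $|\psi_j(x')|^2$. Alice can arrange this. Independently of $\sX$, she draws a pair $(\sU,\sX')$, giving $(j,x')$ the probability $|\psi_j(x')|^2/m$, where $m=\|\psi_0\|^2+\|\psi_1\|^2$. She then announces $\sT=\sX\oplus\sX'$, which is independent of $(\sU,\sX')$. Given $\sT$, the systems of Bob and Eve are those for the string $\sX'$, up to a known relabeling and a known unitary. Therefore
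$$I(\sU:\sY|\sT)-I(\sU:E|\sT)=\frac1m\big[\cE(\Theta_0^E,\Theta_1^E)-\cE(\Theta_0^B,\Theta_1^B)\big]>0\ .$$

The converse is a classical argument. Suppose that $\lambda^2\leq1-\mu$. Let Eve measure each copy in the basis $(|e,0\rangle\pm|e,1\rangle)/\sqrt2$, and call the outcomes $\sW$. She learns $e$, together with a bit that equals $x$ with probability $(1+t_e)/2$, where $t_e^2=1-D_e^2/P_e^2$. Note that $\sum_eP_et_e^2=1-\mu$.

For a single copy, give $x$ the distribution $(1\pm r)/2$. With $H$ denoting Shannon entropy,
$$\frac{{\rm d}^2}{{\rm d}r^2}\big[H(\sW)-H(\sY)\big]=\frac{\lambda^2}{1-\lambda^2r^2}-\sum_eP_e\frac{t_e^2}{1-t_e^2r^2}\leq0\ ,$$
because $s\mapsto s/(1-sr^2)$ is convex and increasing on $[0,1]$ for $|r|<1$. This concavity gives $I(\sU:\sY)\leq I(\sU:\sW)$ for every distribution of $x$ and every $\sU$ generated from $x$.

For $N$ copies, put $\sC_j=(\sT,\sY_1,\dots,\sY_{j-1},\sW_{j+1},\dots,\sW_N)$. The telescoping identity used in \cite{CK} reads
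$$I(\sU:\sY|\sT)-I(\sU:\sW|\sT)=\sum_{j=1}^N\big[I(\sU:\sY_j|\sC_j)-I(\sU:\sW_j|\sC_j)\big]\ .$$
Given $\sX_j$, the pair $(\sY_j,\sW_j)$ is independent of $(\sU,\sC_j)$. Hence each term is non-positive, by the case of a single copy. Since $I(\sU:\sW|\sT)\leq I(\sU:E|\sT)$, \eqref{dw} gives $K_\to=0$.
\end{proof}

\begin{cl}[BB84 and six-state thresholds]\label{qkd}
Let $q\leq1/2$ be the observed error rate. With one-way post-processing, BB84 has a positive asymptotic key rate if and only if $q<(2-\sqrt2)/4=0.1464\ldots$ The six-state protocol has a positive rate if and only if $1-8q+12q^2-4q^3>0$, that is, $q<0.1624\ldots$
\end{cl}

\begin{proof}
In both cases $\lambda=1-2q$. In the six-state protocol, $P(0,0)=1-3q/2$ and the other three probabilities equal $q/2$. Hence $\mu=(1-2q)^2/(1-q)$, and $\lambda^2+\mu>1$ is the stated cubic inequality.

In BB84, one knows only that $P_1=q$ and $D_0+D_1=1-2q$. If the two errors are independent, then $\mu=(1-2q)^2$, and Theorem~\ref{key} gives the stated threshold. In this case Eve holds the bit $e$, which is independent of $x$, and one of two pure states with overlap $1-2q$.

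For any other admissible $P$, Eve's two states have the purifications $\sum_e|e\rangle\otimes\phi_{x,e}$, whose overlap is again $1-2q$. They can therefore be produced by a channel from her states in the independent case. The joint law of $\sX$ and $\sY$ does not change. So the same choice of $N$, $\sU$ and $\sT$ gives at least the same rate against every admissible $P$.
\end{proof}

These results locate the thresholds, but they give no useful estimate of the rates near them. The small code word has a relative weight that is exponentially small in $L^2$, and we have not tracked how $L$ and $N$ depend on the distance to the threshold. Finding the true rates calls for a quantitative form of Lemma~\ref{hardy}.

The depolarizing channel is also not settled. Its threshold lies between $0.2196$ and the no-cloning value $1/4$. By Theorem~\ref{main}, what remains is a question about one operator inequality: For which $p$ does \eqref{clone} hold for all tensor powers?

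\end{document}
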